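\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\TT{\mathbb{T}}
\def\Q{\mathcal{Q}}
\def\I{\mathcal{I}}
\def\J{\mathcal{J}}
\def\T{\mathcal{T}}
\def\one{\mathbf{1}}
\newcommand{\av}[2]{\langle #1\rangle_{#2}}
\DeclareMathOperator{\dist}{dist}

\newtheorem{thm}{Theorem}
\newtheorem{obs}[thm]{Observation}
\newtheorem{defn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{conj}{Conjecture}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem*{mainprop}{Main Proposition}
\newtheorem{prop}{Proposition}

\begin{document}

\title[A short proof of the Polynomial Carleson theorem]{A short proof of the Polynomial Carleson theorem in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of the theorem of Lie and Zorin-Kranich that the Polynomial Carleson operator is bounded on $L^p$, $1<p<\infty$, in every dimension. The proof also bounds its weak $L^p$ norm by a multiple of $p^2/(p-1)$.

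No tiles, forests or orthogonality between trees are used. A greedy algorithm extracts a small family of phases from the function. Outside an exceptional set, every other phase is compared pointwise with these.
\end{abstract}

\maketitle

\section{\bf Introduction}

The purpose of this note is to give a short and complete proof of the following conjecture of E.~Stein, which is now a theorem of Lie \cite{lvPC,lvN} and Zorin-Kranich \cite{zk}.

\begin{conj}[\cite{s2}, \cite{sw}]
Fix integers $m,d\geq 1$ and $G\in\{\R,\TT\}$. Write $\Q=\Q_{d,m}$ for the space of real polynomials on $\R^m$ that have degree at most $d$ and vanish at the origin. To a Calder\'on--Zygmund kernel $K$ associate the Polynomial Carleson operator
\begin{equation}\label{polcarl}
C_{d,m}f(x):=\sup_{Q\in\Q}\Big|\int_{G^m}e^{iQ(y)}\,K(y)\,f(x-y)\,dy\Big|.
\end{equation}
Then, for every $1<p<\infty$,
\begin{equation}\label{bound}
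\|C_{d,m}f\|_{L^p(G^m)}\lesssim_p\|f\|_{L^p(G^m)}.
\end{equation}
\end{conj}

As in \cite{lvN}, the kernel $K$ is a tempered distribution on $\R^m$ such that
\begin{itemize}
\item $\widehat K$ is bounded;
\item away from the origin, $K$ is a $C^1$ function with $|K(y)|\lesssim|y|^{-m}$ and $|\nabla K(y)|\lesssim|y|^{-m-1}$.
\end{itemize}
When $G=\TT$, the function $f$ is periodic and $y$ runs over $[-\frac12,\frac12)^m$. For Schwartz (or smooth periodic) $f$, the integral in \eqref{polcarl} is the action of the distribution $K$. For general $f$, truncated integrals and principal values are controlled by
\[
C^*_{d,m}f(x):=\sup_{Q\in\Q}\ \sup_{0<r<r'}\Big|\int_{r<|x-y|<r'}K(x-y)\,e^{-iQ(y)}f(y)\,dy\Big|.
\]
Here we used that $y\mapsto Q(x-y)$ runs through $\Q$, up to additive constants, when $Q$ does.

\begin{mainthm}
Let $K$ be as above and $1<p<\infty$. Then \eqref{bound} holds for $G=\R$ and for $G=\TT$. Moreover, $C^*_{d,m}$ is bounded on $L^p(\R^m)$, and
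\begin{equation}\label{weak}
\|C^*_{d,m}f\|_{L^{p,\infty}(\R^m)}\lesssim \frac{p^2}{p-1}\,\|f\|_{L^p(\R^m)}
\end{equation}
with a constant independent of $p$.
\end{mainthm}

\begin{obs}\label{gen}
Translation invariance plays no role. Our proof gives the assertions on $C^*_{d,m}$ also when $K(x-y)$ is replaced by the kernel $K(x,y)$ of an $L^2$-bounded operator that obeys the standard size estimate and the standard $\tau$-H\"older estimates in both variables, $0<\tau\le1$. This is the setting of \cite{zk}. For the Main Theorem, read $\tau=1$ throughout.
\end{obs}

The case $m=d=1$ goes back to Carleson \cite{c1} and Hunt \cite{hu}, with later proofs by Fefferman \cite{f} and by Lacey and Thiele \cite{lt3}. Sj\"olin \cite{sj} treated linear phases in higher dimensions, and Stein and Wainger \cite{sw} treated phases with no linear part. Lie settled dimension one in \cite{q,lvPC}. In higher dimensions, the range $p\ge2$ was obtained in the first version of \cite{zk}, and the full range in \cite{lvN} and in the final version of \cite{zk}. Becker, van Doorn, Jamneshan, Srivastava and Thiele \cite{bd} extended the theory to doubling metric measure spaces.

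The proofs in \cite{q,lvPC,lvN,zk,bd} all follow Fefferman. They linearize the supremum, cut the operator into tiles, sort the tiles by mass into antichains and forests, and prove almost orthogonality estimates for both. We instead decompose the function and argue pointwise outside an exceptional set, as Carleson did. The closest arguments we know are the Walsh proof in Demeter's survey \cite[Section 4]{dem} and Di Plinio's recent proof for linear phases on the line \cite{dp}. Section \ref{remarks} compares the methods and gives the origin of each ingredient.

Our proof has three steps. The integer $n$ refers to local averages of $e^{-iQ}f$ of size about $2^{-n}$.
\begin{enumerate}
\item A greedy algorithm selects pairs (cube, phase), called \emph{tops}, of total volume $2^{O(n)}\|f\|_p^p$. Outside a small set, any phase that produces an average larger than $2^{-n}$ lies within distance $2^{O(n)}$ of the phase of a top.
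\item For one fixed phase, consider the singular integral truncated to the scales at which the averages are still below $2^{-n}$. Its normalized $L^q$ norm is $O(q\,2^{-\tau n})$ for every $q\geq2$.
\item For a fixed point and an arbitrary phase, the scales split into consecutive blocks, one for each $n$. After $O(n)$ scales are removed from a block, the phase can be replaced there by the phase of a single top.
\end{enumerate}
The proof is short because the first step may lose any fixed power of $2^n$. The loss in volume is absorbed by taking $q$ large, and the loss in distance costs only $O(n)$ scales.

The only results that we quote are the Hardy--Littlewood maximal theorem, the $L^q$ bound \eqref{cotlar} for maximal truncations of an \emph{unmodulated} singular integral, and Marcinkiewicz interpolation.

\section{\bf Notations and the geometric factor}

Implicit constants, and constants denoted by $C$, depend only on $m$, $d$ and the kernel, unless a subscript says otherwise. We write $p'=p/(p-1)$, so that $pp'=p^2/(p-1)$.

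A \emph{cube} $I\subset\R^m$ is a product of half-open intervals $[s,s+l(I))$ of a common length $l(I)$. The concentric cube of side $\lambda\, l(I)$ is $\lambda I$, and $I_k(x)$ is the cube with center $x$ and side $2^k$. Dyadic cubes are those of the standard grid, at all scales. If $I\subset J$ and $\lambda\ge1$, then $\lambda I\subset\lambda J$. Also,
\begin{equation}\label{triple}
I\cap J\ne\emptyset\ \text{ and }\ l(I)\le l(J)\quad\Longrightarrow\quad I\subset 3J.
\end{equation}

For a locally integrable function $h$ and $Q\in\Q$ we set
\[
h_Q:=e^{-iQ}h,\qquad \av{h}{I}:=\frac1{|I|}\int_Ih,\qquad Mh(x):=\sup_{I\ni x}\,\av{|h|}{I}.
\]
The maximal theorem says that $M$ is of weak type $(1,1)$ and that $\|Mh\|_r\lesssim r'\|h\|_r$ for $1<r<\infty$.

Following \cite{lvPC,lvN}, we measure a phase on a cube by its \emph{geometric factor}
\[
\Delta_Q(I):=l(I)\,\sup_I|\nabla Q|.
\]
For fixed $I$ this is a norm on $\Q$. For cubes $J\subset I$ we have
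\begin{equation}\label{scal}
\frac{l(I)}{l(J)}\,\Delta_Q(J)\le\Delta_Q(I)\lesssim\Big(\frac{l(I)}{l(J)}\Big)^d\Delta_Q(J).
\end{equation}
The first inequality is immediate. For the second, translate and dilate so that $J=[0,1)^m$. Then $\nabla Q$ has degree at most $d-1$, and its coefficients are $O(\Delta_Q(J))$ by equivalence of norms in finite dimensions.

\section{\bf Discretization}\label{discr}

Only the scales are discretized. Fix a smooth function $0\le\chi\le1$ on $\R^m$ with $\chi(z)=1$ for $|z|\le\frac18$ and $\chi(z)=0$ for $|z|\ge\frac14$. Write $K(x,y)=K(x-y)$. For integers $k$ and $a\le b$, put
\begin{gather*}
\psi_k(x,y):=K(x,y)\big[\chi(2^{-k}(x-y))-\chi(2^{1-k}(x-y))\big],\\
T_kh(x):=\int\psi_k(x,y)\,h(y)\,dy,\qquad T_{a,b}:=\sum_{k=a}^bT_k.
\end{gather*}
The kernel estimates give
\begin{gather}
|\psi_k(x,y)|\lesssim2^{-km}\,\one_{I_k(x)}(y),\label{K1}\\
|\psi_k(x,y)-\psi_k(x,y')|\lesssim2^{-km}\,(2^{-k}|y-y'|)^\tau.\label{K2}
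\end{gather}
If $2^a\le r<2^{a+1}$ and $2^b\le r'<2^{b+1}$, then $T_{a,b}h(x)$ differs by $O(Mh(x))$ from the integral of $K(x,y)h(y)$ over $r<|x-y|<r'$. The classical theorem of Calder\'on, Zygmund and Cotlar on maximal truncations (see \cite[Chapter I]{sth} or \cite[Section 4.2]{gr}) therefore reads\footnote{The linear growth in $q$ matters only for the constant in \eqref{weak}.}
\begin{equation}\label{cotlar}
\Big\|\sup_{a\le b}|T_{a,b}h|\Big\|_q\lesssim q\,\|h\|_q,\qquad 2\le q<\infty.
\end{equation}
Properties \eqref{K1}--\eqref{cotlar} hold equally for the kernels of Observation \ref{gen}. They are the only estimates on $K$ used after this section.

Define the sublinear operator
\[
Tf(x):=\sup_{Q\in\Q}\ \sup_{a\le b}|T_{a,b}f_Q(x)|.
\]
The function $Tf$ is measurable, being a supremum of continuous functions. We will prove that
\begin{equation}\label{goal}
\|Tf\|_{L^{p,\infty}(\R^m)}\lesssim pp'\,\|f\|_{L^p(\R^m)},\qquad1<p<\infty.
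\end{equation}

Let us check that \eqref{goal} implies the Main Theorem. By Marcinkiewicz interpolation, $T$ is then bounded on every $L^p$, $1<p<\infty$. The assertions on $C^*_{d,m}$ follow from $C^*_{d,m}f\le Tf+C\,Mf$.

Next, let $f$ be a Schwartz function, $\phi(y)=e^{iQ(y)}f(x-y)$ and $r=2^{a-1}$. Letting $b\to\infty$ in the definition of $T$ gives $|\langle K,(1-\chi(\cdot/r))\phi\rangle|\le Tf(x)$. On the other hand,
\[
|\langle K,\chi(\cdot/r)\phi\rangle|\lesssim\|\widehat K\|_\infty\,\big\|\big(\chi\,\phi(r\,\cdot)\big)^{\wedge}\big\|_1
\longrightarrow\|\widehat K\|_\infty\|\widehat\chi\|_1\,|f(x)|\qquad(r\to0).
\]
Hence $C_{d,m}f\le Tf+C|f|$, which proves \eqref{bound} for $G=\R$.

For $G=\TT$ and $x\in[-\frac12,\frac12)^m$, write $K=\chi K+(1-\chi)K$. The same argument, with $b=0$, bounds the contribution of $\chi K$ by $T(f\one_{[-1,1]^m})(x)+C|f(x)|$. The function $(1-\chi)K$ is bounded, so it contributes $O(\|f\|_{L^1(\TT^m)})$.

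\section{\bf Quantifying the interactions between phases}

\subsection{Properties of $T_k$}

Nearby phases produce almost the same output:
\begin{equation}\label{change}
\big|T_kf_Q(x)-e^{i(\theta-Q)(x)}\,T_kf_\theta(x)\big|\lesssim\Delta_{Q-\theta}(I_k(x))\,Mf(x),\qquad Q,\theta\in\Q.
\end{equation}
This follows from \eqref{K1}, since $f_Q=e^{i(\theta-Q)}f_\theta$ and $\theta-Q$ varies by $O(\Delta_{Q-\theta}(I_k(x)))$ on $I_k(x)$. Note that the unimodular factor in \eqref{change} does not depend on $k$.

Also, for every cube $L$,
\begin{equation}\label{cancel}
\big|T_k\big((h-\av{h}{L})\one_L\big)(x)\big|\lesssim2^{-km}\,(2^{-k}l(L))^\tau\int_L|h|.
\end{equation}
To see this, subtract from $\psi_k(x,\cdot)$ its value at the center of $L$ and use \eqref{K2}.

\subsection{A Van der Corput estimate}

The next lemma is a weak form of the estimate of Stein and Wainger \cite{sw}, who obtain the exponent $1/d$. Any positive exponent suffices for us, so we include the standard short proof.

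\begin{lem}\label{vdc}{\rm[\textsf{Correlation of two phases}]}
For every cube $I$ and every nonzero $Q\in\Q$,
\[
|\av{e^{iQ}}{I}|\lesssim\Delta_Q(I)^{-\frac1{2d}}.
\]
\end{lem}

\begin{proof}
Translating, dilating and permuting the coordinates, we may assume that $I=[0,1)^m$ and that $P:=\partial_1Q$ satisfies $\lambda:=\sup_I|P|\approx\Delta_Q(I)$. We may also assume $\lambda\ge1$. Let $E:=\{x\in I:|P(x)|\le\lambda^{1/2}\}$, and pick $x_0\in\overline I$ with $|P(x_0)|=\lambda$.

Suppose that a ray from $x_0$ meets $E$ in a set of length $s>0$. This set contains $d+1$ points at mutual distances at least $s/(3d)$. Lagrange interpolation at these points gives $\lambda=|P(x_0)|\lesssim\lambda^{1/2}s^{-d}$, that is, $s\lesssim\lambda^{-1/(2d)}$. Polar coordinates about $x_0$ now give $|E|\lesssim\lambda^{-1/(2d)}$.

On each line parallel to the first axis, $I\setminus E$ splits into $O(d)$ intervals on which $P$ is monotone and $|P|>\lambda^{1/2}$. On each such interval, integrating $e^{iQ}=(iP)^{-1}\partial_1e^{iQ}$ by parts gives $O(\lambda^{-1/2})$. Thus $|\int_{I\setminus E}e^{iQ}|\lesssim\lambda^{-1/2}$.
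\end{proof}

\subsection{Control over the large averages}

The following lemma contains the only orthogonality argument of the paper.

\begin{lem}\label{greedy}{\rm[\textsf{Greedy selection}]}
Let $v\in L^2(\R^m)$ and $\delta>0$. There are an at most countable family of pairs $(L_j,\theta_j)$, with $L_j$ a dyadic cube and $\theta_j\in\Q$, and a function $N$ such that
\[
N\ge\sum_j\one_{L_j},\qquad\int N\le\delta^{-2}\|v\|_2^2,
\]
and the following holds. If $L$ is a dyadic cube, $Q\in\Q$ and $|\av{v_Q}{L}|>2\delta$, then for some $j$
\[
L\subset L_j\qquad\text{and}\qquad\Delta_{Q-\theta_j}(L)\lesssim\av{N}{L}^{2d}.
\]
\end{lem}

\begin{proof}
Since $\av{|v|}{L}\le|L|^{-1/2}\|v\|_2$, there is a dyadic scale at and above which all averages of $|v|$ are at most $\delta$. Start at this scale with the remainder $u:=v$, and go through the dyadic scales in decreasing order.

At each scale, repeat the following step for as long as possible. Find a dyadic cube $L$ of this scale and $\theta\in\Q$ such that $c:=\av{u_\theta}{L}$ satisfies $|c|>\delta$. Record the triple $(L,\theta,c)$, and replace $u$ by $u-c\,e^{i\theta}\one_L$.

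By Pythagoras' theorem, such a step lowers $\|u\|_2^2$ by exactly $|c|^2|L|>\delta^2|L|$. So each scale is finished after finitely many steps, and the recorded triples $(L_j,\theta_j,c_j)$ satisfy $\sum_j|c_j|^2|L_j|\le\|v\|_2^2$. Hence
\[
N:=\delta^{-2}\sum_j|c_j|^2\,\one_{L_j}
\]
has the first two properties.

Now let $|\av{v_Q}{L}|>2\delta$. When the scale of $L$ is finished, the remainder satisfies $|\av{u_Q}{L}|\le\delta$, and on $L$ we have $v-u=\sum_{j:\,L_j\supset L}c_je^{i\theta_j}$. Therefore
\[
\sum_{j:\,L_j\supset L}|c_j|\,\big|\av{e^{i(\theta_j-Q)}}{L}\big|>\delta,
\qquad\text{while}\qquad
\sum_{j:\,L_j\supset L}|c_j|\le\delta\,\av{N}{L}
\]
because $|c_j|>\delta$. So some $j$ with $L_j\supset L$ has $|\av{e^{i(\theta_j-Q)}}{L}|>\av{N}{L}^{-1}$. Lemma \ref{vdc} finishes the proof.
\end{proof}

\section{\bf The proof of the main theorem}

It remains to prove \eqref{goal}. Fix $1<p<\infty$ and a nonzero $f\in L^p(\R^m)$. The argument rests on two definitions.

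\begin{defn}\label{flat}{\rm[\textsf{Flatness}]}
Let $n\ge0$ be an integer. A locally integrable function $h$ is {\bf $n$-flat} at a cube $I$ if
\[
|\av{h}{L}|\le2^{-n}\quad\text{for every dyadic cube $L$ with }I\subset2^{n+3}L.
\]
\end{defn}

\begin{defn}\label{level}{\rm[\textsf{Level of a phase on a cube}]}
For a cube $I$ and $Q\in\Q$, the {\bf level} $\nu(I,Q)$ is the least $n\ge0$ for which there is $Q'\in\Q$ such that
\[
\Delta_{Q-Q'}(I)\le1\quad\text{and}\quad f_{Q'}\text{ is not $n$-flat at }I.
\]
\end{defn}

The level is finite. Indeed, $\av{f_Q}{L}\ne0$ for some dyadic cube $L$, and this cube violates $n$-flatness for all large $n$.

Flatness tests cubes much smaller than $I$, on which the kernel is nearly constant. This gives the following estimate.

\begin{lem}\label{onescale}{\rm[\textsf{Control over a single scale}]}
If $Mh(x)\le1$ and $h$ is $n$-flat at $I_k(x)$, then $|T_kh(x)|\lesssim2^{-\tau n}$.
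\end{lem}

\begin{proof}
Let $L$ run over the dyadic cubes of side $2^{k-n}$ that meet $I_k(x)$. Each satisfies $L\subset3I_k(x)$ and $I_k(x)\subset2^{n+3}L$. So $g:=\sum_L\av{h}{L}\one_L$ is bounded by $2^{-n}$, and $|T_kg(x)|\lesssim2^{-n}$ by \eqref{K1}. Summing \eqref{cancel} over $L$ gives $|T_k(h-g)(x)|\lesssim2^{-\tau n}Mh(x)$.
\end{proof}

\subsection{\bf Partitioning the scales}

Our first exceptional set is
\begin{equation}\label{F0}
F_0:=\{M(|f|^p)>8^{-mp}\},\qquad|F_0|\lesssim8^{mp}\|f\|_p^p.
\end{equation}
Let $x\notin F_0$. Then $Mf(x)\le8^{-m}$ by H\"older's inequality, so $\av{|f|}{L}\le1$ whenever $x\in8L$. Thus every $f_{Q'}$ is $0$-flat at every cube containing $x$. It follows that $\nu(I_k(x),Q)\ge1$ for all $k$ and $Q$.

The level is monotone:
\begin{equation}\label{mono}
J\subset I\quad\Longrightarrow\quad\nu(J,Q)\le\nu(I,Q).
\end{equation}
Indeed, both conditions $I\subset2^{n+3}L$ and $\Delta_{Q-Q'}(I)\le1$ pass from $I$ to $J$. For fixed $x$ and $Q$, the scales $k$ with $\nu(I_k(x),Q)=n$ are therefore consecutive. Define
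\[
S_n(x):=\sup|T_{a,b}f_Q(x)|,
\]
where the supremum is over all $Q\in\Q$ and $a\le b$ such that $\nu(I_k(x),Q)=n$ for $a\le k\le b$. Here and below, an empty supremum is zero. Splitting an arbitrary range of scales according to the level, we obtain
\begin{equation}\label{split}
Tf(x)\le\sum_{n\ge1}S_n(x),\qquad x\notin F_0.
\end{equation}

\subsection{\bf Main Proposition}

\begin{mainprop}
There is an exponent $q$, independent of $f$, with $2\le q\lesssim pp'$ and the following property. For every $n\ge1$ there are a set $F_n$ and a function $W_n\geq0$ such that
\begin{equation}\label{mp1}
|F_n|\lesssim2^{-n}\|f\|_p^p,\qquad\|W_n\|_q\lesssim q\,2^{-\tau n/2}\,\|f\|_p^{p/q},
\end{equation}
and
\begin{equation}\label{mp2}
S_n(x)\le C\,q\,n\,2^{-\tau n}+W_n(x)\qquad\text{for all }x\notin F_0\cup F_n.
\end{equation}
\end{mainprop}

This implies \eqref{goal}. Indeed, $W:=\sum_{n\geq1}W_n$ satisfies $\|W\|_q\le C_1q\,\|f\|_p^{p/q}$ for some constant $C_1$. By Chebyshev's inequality, $|\{W>C_1q\}|\le\|f\|_p^p$. Outside this set and $\bigcup_{n\ge0}F_n$, estimates \eqref{split} and \eqref{mp2} give $Tf\lesssim q\lesssim pp'$. So, for some constant $C_2$,
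\[
|\{Tf>C_2\,pp'\}|\lesssim8^{mp}\|f\|_p^p.
\]
Applying this to $C_2\,pp'f/\lambda$, where $\lambda>0$, and taking $p$-th roots, we get \eqref{goal}.

\subsection{\bf Reduction of the main proposition}

A \emph{top} is a pair $(R,\theta)$ consisting of a cube $R$ and a phase $\theta\in\Q$. We deduce the Main Proposition from the next two statements. No phase appears in the second one.

\begin{prop}\label{P1}{\rm[\textsf{Selection of the tops}]}
There is an integer $B$, independent of $f$, with $1\le B\lesssim pp'$ and the following property. For every $n\ge1$ there are a set $F_n$ and an at most countable family $\T_n$ of tops such that
\[
|F_n|\lesssim2^{-n}\|f\|_p^p,\qquad\sum_{(R,\theta)\in\T_n}|R|\le2^{Bn}\|f\|_p^p.
\]
Moreover, whenever $\nu(I,Q)=n$ and $I\not\subset F_0\cup F_n$, some $(R,\theta)\in\T_n$ satisfies
\[
I\subset R\qquad\text{and}\qquad\Delta_{Q-\theta}(I)\le2^{Bn}.
\]
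\end{prop}

\begin{prop}\label{P2}{\rm[\textsf{Control over a single top}]}
Let $h$ be locally integrable, $R$ a cube and $n\ge0$. Call a triple $(x,a,b)$ with $a\le b$ \emph{admissible} if
\[
Mh(x)\le1,\qquad I_b(x)\subset R,\qquad h\text{ is $n$-flat at }I_a(x).
\]
Let $V_{n,R}h(x)$ be the supremum of $|T_{a,b}h(x)|$ over all $a,b$ for which $(x,a,b)$ is admissible. Then
\[
\|V_{n,R}h\|_q\lesssim q\,2^{-\tau n}\,|R|^{1/q},\qquad2\le q<\infty.
\]
\end{prop}

\begin{proof}[Proof of the Main Proposition]
Take $B$, $F_n$ and $\T_n$ from Proposition \ref{P1}, and set
\[
q:=\frac{2B}{\tau},\qquad W_n:=\Big(\sum_{(R,\theta)\in\T_n}(V_{n-1,R}f_\theta)^q\Big)^{1/q}.
\]
The two propositions give $\|W_n\|_q\lesssim q\,2^{-\tau n}\,2^{Bn/q}\,\|f\|_p^{p/q}$. This proves \eqref{mp1}.

To prove \eqref{mp2}, fix $x\notin F_0\cup F_n$ and write $I_k=I_k(x)$. Recall that $Mf(x)\le1$. Let $Q\in\Q$ and $a\le b$ satisfy $\nu(I_k,Q)=n$ for $a\le k\le b$. By the minimality in Definition \ref{level},
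\begin{equation}\label{key}
a\le k\le b,\ \ \Delta_{Q-Q'}(I_k)\le1\quad\Longrightarrow\quad f_{Q'}\text{ is $(n-1)$-flat at }I_k.
\end{equation}
Proposition \ref{P1} provides $(R,\theta)\in\T_n$ with $I_b\subset R$ and $\Delta_{Q-\theta}(I_b)\le2^{Bn}$. We cut the range $a\le k\le b$ at
\[
c:=b-(B+1)n.
\]

\emph{The scales $k>c$.} There are at most $(B+1)n\le qn$ of them. Each satisfies $|T_kf_Q(x)|\lesssim2^{-\tau n}$, by \eqref{key} with $Q'=Q$ and Lemma \ref{onescale}. If $c<a$, this already proves the required bound.

\emph{The scales $a\le k\le c$.} By the first inequality in \eqref{scal},
\begin{equation}\label{close}
\Delta_{Q-\theta}(I_k)\le2^{k-b}\,2^{Bn}=2^{k-c}\,2^{-n}.
\end{equation}
Summing \eqref{change} over these scales gives
\[
|T_{a,c}f_Q(x)|\le|T_{a,c}f_\theta(x)|+C\,2^{-n}.
\]
By \eqref{close} we also have $\Delta_{Q-\theta}(I_a)\le1$, so $f_\theta$ is $(n-1)$-flat at $I_a$ by \eqref{key}. Since $I_c\subset R$ and $Mf_\theta(x)\le1$, we conclude that
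\[
|T_{a,c}f_\theta(x)|\le V_{n-1,R}f_\theta(x)\le W_n(x).
\]
Adding the two ranges proves \eqref{mp2}.
\end{proof}

\section{\bf The proofs of Propositions 1 and 2}

\subsection{Proof of Proposition \ref{P1}}

Fix $n\ge1$. We truncate $f$ so that it lies in $L^2$. Put
\[
\delta:=2^{-n-2},\qquad H:=(2^{mn}/\delta)^{\frac1{p-1}},\qquad v:=f\,\one_{\{\delta<|f|\le H\}}.
\]
Then $|v|^2\le\delta^{2-p}|f|^p$ if $p\ge2$, and $|v|^2\le H|f|^p$ if $p<2$. Since $\delta^{-1}\le2^{3n}$, in both cases
\[
\delta^{-2}\|v\|_2^2\le2^{An}\|f\|_p^p,\qquad\text{where }A:=(m+6)\,pp'.
\]
Apply Lemma \ref{greedy} to $v$ and $\delta$, and define
\[
\T_n:=\{(2^{n+3}L_j,\theta_j)\}_j,\qquad F_n:=\{MN>2^{(A+1)n}\}.
\]
We have $\sum_j|L_j|\le\int N\le2^{An}\|f\|_p^p$. Hence the tops have total volume at most $2^{(A+4m)n}\|f\|_p^p$, and $|F_n|\lesssim2^{-n}\|f\|_p^p$ by the maximal theorem.

Suppose that $\nu(I,Q)=n$ and $I\not\subset F_0\cup F_n$. By Definition \ref{level}, there are $Q'\in\Q$ and a dyadic cube $L$ with
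\[
\Delta_{Q-Q'}(I)\le1,\qquad I\subset2^{n+3}L,\qquad|\av{f_{Q'}}{L}|>2^{-n}=4\delta.
\]
The cube $2^{n+3}L$ contains a point outside $F_0\cup F_n$. Therefore
\[
\av{|f|^p}{L}\le2^{(n+3)m}\,8^{-mp}\le2^{mn},\qquad\av{N}{L}\le2^{(A+1+4m)n}.
\]
Since $|f-v|\le\delta+H^{1-p}|f|^p$, the first bound gives $\av{|f-v|}{L}\le2\delta$. Thus $|\av{v_{Q'}}{L}|>2\delta$.

Lemma \ref{greedy} now yields $j$ with $L\subset L_j$ and $\Delta_{Q'-\theta_j}(L)\lesssim\av{N}{L}^{2d}$. Then $I\subset2^{n+3}L\subset2^{n+3}L_j$, and by \eqref{scal}
\[
\Delta_{Q-\theta_j}(I)\le1+\Delta_{Q'-\theta_j}(2^{n+3}L)\lesssim2^{(n+3)d}\,2^{2d(A+1+4m)n}.
\]
As $n\ge1$, all the claims hold with $B=\lceil CA\rceil$ for a large enough constant $C$.\qed

\subsection{Proof of Proposition \ref{P2}}

For fixed $a$ and $b$, admissibility is a Borel condition on $x$, so $V_{n,R}h$ is measurable. By monotone convergence we may restrict to admissible triples with $a\ge a_0$, provided that our bounds do not depend on $a_0$. Let $\I$ be the family of the cubes $I_a(x)$ coming from these triples. We may assume that $\I$ is not empty. All its members lie in $R$.

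\emph{Step 1: a Calder\'on--Zygmund decomposition.}
Consider the dyadic cubes $J$ that meet $R$ and for which $3J$ contains no member of $\I$. All sufficiently small dyadic cubes meeting $R$ qualify. By \eqref{triple}, no cube with $l(J)\ge l(R)$ does. The maximal qualifying cubes thus form a disjoint family $\J$ with
\[
R\subset\bigcup_{J\in\J}J\subset3R.
\]

Let $J\in\J$. By maximality, the triple of its dyadic parent contains some $I\in\I$, and so $I\subset7J$. At the center of $I$ we have $Mh\le1$, whence
\begin{equation}\label{avJ}
\av{|h|}{J}\le7^m.
\end{equation}
Divide $J$ into dyadic cubes $L$ of side $2^{-n}l(J)$. For each of them, $2^{n+3}L$ has side $8\,l(J)$ and its center lies in the interior of $J$. Hence $I\subset7J\subset2^{n+3}L$. Since $h$ is $n$-flat at $I$, it follows that $|\av{h}{L}|\le2^{-n}$.

Let $g:=\sum_L\av{h}{L}\one_L$, the sum running over these cubes $L$ for all $J\in\J$. Then $|g|\le2^{-n}\one_{3R}$, and \eqref{cotlar} gives
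\begin{equation}\label{good}
\Big\|\sup_{a\le b}|T_{a,b}g|\Big\|_q\lesssim q\,2^{-n}|R|^{1/q}.
\end{equation}

\emph{Step 2: a pointwise bound for the remainder.}
Let $(x,a,b)$ be admissible with $a\geq a_0$, and let $a\le k\le b$. The function $\psi_k(x,\cdot)$ vanishes outside $I_k(x)\subset R$. By \eqref{cancel} and \eqref{avJ},
\[
|T_k(h-g)(x)|\lesssim2^{-\tau n}\sum_{J\in\J:\ J\cap I_k(x)\ne\emptyset}\Big(\frac{l(J)}{2^k}\Big)^{m+\tau}.
\]
Every $J$ in this sum has $l(J)<2^k$. Otherwise \eqref{triple} would give $I_a(x)\subset I_k(x)\subset3J$, contrary to the definition of $\J$. Hence $l(J)+\dist(x,J)\lesssim2^k$. Summing the geometric series in $k$ for each $J$, we obtain
\begin{equation}\label{bad}
|T_{a,b}(h-g)(x)|\lesssim2^{-\tau n}\mu(x),\qquad\mu(x):=\sum_{J\in\J}\Big(1+\frac{\dist(x,J)}{l(J)}\Big)^{-m-\tau}.
\end{equation}

\emph{Step 3: the norm of $\mu$.}
For $w\ge0$ with $\|w\|_{q'}=1$,
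\begin{align*}
\int\mu\,w&\lesssim\sum_{J\in\J}\sum_{s\ge0}2^{-s(m+\tau)}\int_{2^sJ}w
\lesssim\sum_{J\in\J}|J|\,\inf_JMw\\
&\le\int_{3R}Mw\le|3R|^{1/q}\,\|Mw\|_{q'}\lesssim q\,|R|^{1/q}.
\end{align*}
By duality, $\|\mu\|_q\lesssim q\,|R|^{1/q}$. Together with \eqref{good} and \eqref{bad}, this proves Proposition \ref{P2} and completes the proof of the Main Theorem.\qed

\section{\bf Remarks}\label{remarks}

1) We first explain why the machinery of \cite{lvPC,lvN,zk,bd} is not needed. Those papers classify tiles by their mass, which measures how often the linearizing phase visits a tile. A tree of mass $2^{-n}$ gains $2^{-n/q}$ in $L^q$, and about $2^n$ such trees may overlap. No choice of $q$ makes the gain beat the overlap, so the trees must be shown to be almost orthogonal. This is the reason for the separation of trees, the rows, the removal of boundary tiles and the antichain estimates.

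In Proposition \ref{P2} the gain $2^{-\tau n}$ does not deteriorate as $q$ grows. The tops can therefore be summed in $\ell^q$, and two of them are never compared with each other. Nor do we partition the space of polynomials or linearize the supremum. All exponents $p$ are handled together, by the truncation that defines $v$.

\smallskip
2) Most of the ingredients have predecessors.

2.1) The overall plan is Carleson's \cite{c1}: record the large local Fourier coefficients of $f$, discard an exceptional set, and move a general frequency to a recorded one. Its Walsh form, in which a single tree is active at each point and each level, is presented in \cite[Section 4]{dem}. As noted there, a Fourier version is implicit in \cite{dltt}.

2.2) The work closest to ours in method is Di Plinio's \cite{dp}, which treats linear phases on $\R$ for functions with values in a UMD space. It shows that sizes of single tiles suffice in the Fourier setting. Like our level, these sizes involve a supremum over larger intervals and nearby frequencies. Trees are there controlled by maximal truncations, and the levels are summed pointwise outside exceptional sets. That proof works with frequency-localized model sums, a packing estimate for strongly disjoint tiles, and a phase-space projection built from Fourier multipliers. By allowing powers of $2^n$ to be lost, we can use plain averages over cubes in place of all three. Polynomial phases and higher dimensions then require nothing beyond \eqref{scal} and Lemma \ref{vdc}.

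2.3) The algorithm in Lemma \ref{greedy} is the matching pursuit of Mallat and Zhang \cite{mz}, run from coarse scales to fine ones. For linear phases, a construction of the same kind produces the auxiliary trigonometric polynomials in \cite{c1}.

2.4) Building a supremum into a definition in order to get a monotonicity property such as \eqref{mono} is the device behind Fefferman's mass \cite{f}. Its importance is stressed in \cite[Section 7]{lvN}. Discarding $O(n)$ scales to gain a power of $2^n$ is also used in \cite{f,lvPC}, where it serves to separate trees.

2.5) The family $\J$ is the one used in the tree estimate of Lacey and Thiele \cite{lt3}. The function $g$ is a crude substitute for the phase-space projections of \cite{mtt,dp}. The function $\mu$ is a Marcinkiewicz function, of a type already used in \cite{c1}, and the duality argument that bounds it is due to Fefferman and Stein \cite{fs}.

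\smallskip
3) For the classical Carleson operator, the growth $p^2/(p-1)$ in \eqref{weak} was obtained by Hunt \cite{hu} for the restricted weak type norm. The unrestricted bound $O((p-1)^{-1})$ as $p\to1$ was proved by Di Plinio and Fragkos \cite{dpf}, for linear modulations of smooth multipliers. We are not aware of an earlier proof of \eqref{weak} for $d\ge2$.

On the other hand, we reach strong type bounds only through interpolation. We thus do not recover the direct $L^2$ estimate, free of exceptional sets, that is a feature of Lie's method. We also make no claim about the metric space setting of \cite{bd}.

\end{document}
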